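\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\WW}{\mathbb W}\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}\newcommand{\fr}{\mathfrak r}\newcommand{\fe}{\mathfrak e}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
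\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Multiplicities in $2^\infty$-Selmer groups]{Multiplicities in $2^\infty$-Selmer groups and root numbers of orthogonal Artin twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $A$ be an abelian variety over a number field $F$ and $\sigma$ an irreducible orthogonal representation of $\Gal(K/F)$. We prove that the multiplicity of $\sigma$ in the dual $2^\infty$-Selmer group of $A/K$ has the parity predicted by the root number. For odd $p$, Jha, Mandal and Shekhar transfer the analogous statement between congruent ordinary elliptic curves. We thus obtain their conclusion at $p=2$, in absolute form and with none of their hypotheses on the curves or fields. More generally, we prove the $2$-parity conjecture for all pure symplectic Galois representations of number fields.
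\end{abstract}
\maketitle

\section*{Introduction}
Let $A$ be an abelian variety over a number field $F$, let $K/F$ be a finite Galois extension, and let $S_p(A/K)$ be the $p^\infty$-Selmer group. For an irreducible self-dual $\overline\Q_p$-representation $\sigma$ of $\Gal(K/F)$, write $s_p(A,\sigma)$ for its multiplicity in $S_p(A/K)^\vee\otimes\overline\Q_p$, and $W(A/F,\sigma)$ for the global root number. The twisted $p$-parity conjecture predicts
\begin{equation}\label{conj}
W(A/F,\sigma)=(-1)^{s_p(A,\sigma)}.
\end{equation}

Jha, Mandal and Shekhar \cite{JMS} consider odd $p$, orthogonal $\sigma$, and elliptic curves with $E_1[p]\cong E_2[p]$ and good ordinary reduction above $p$. Assuming that $E_1(K)[p]=0$, that $S_p(E_1/K_{\rm cyc})[p]$ is finite, and some conditions on the fields, they show that \eqref{conj} for $E_1$ is equivalent to \eqref{conj} for $E_2$. Other relative results, again for odd $p$, are in \cite{Ne,BKNO,GJS}. For $p=2$ and $\sigma=1$, Monsky \cite{Mon} proved \eqref{conj} for elliptic curves over $\Q$, and Dokchitser--Dokchitser \cite{DD} proved it for elliptic curves with a $2$-isogeny and for quadratic base changes. We settle the case $p=2$ for all orthogonal twists.

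\begin{theorem}[Corollary \ref{twists}]
Let $A$ be any abelian variety over any number field $F$, and let $\sigma$ be irreducible and orthogonal. Then $W(A/F,\sigma)=(-1)^{s_2(A,\sigma)}$. In particular, for any two elliptic curves over $F$,
\[\frac{W(E_1/F,\sigma)}{W(E_2/F,\sigma)}=(-1)^{s_2(E_1,\sigma)-s_2(E_2,\sigma)}.\]
\end{theorem}

The character of $\sigma$ need not be rational, so this does not reduce to the untwisted conjecture for an auxiliary abelian variety. We deduce it from a statement about Galois representations. A $2$-adic representation $V$ of $G_F$ is \emph{symplectic} if it has a perfect alternating pairing with values in the cyclotomic character. It is \emph{pure} if it is finitely ramified, de Rham above $2$, and all its Weil--Deligne representations are pure of weight $-1$. For such $V$, of dimension $2n$, put $s(V)=\dim H^1_f(F,V)$. Let $W(V)$ be the product of the finite local root numbers and of $W_\infty=(-1)^{nr_2(F)+\sum a}$, where $a$ runs over the positive Hodge--Tate weights at all embeddings.

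\begin{theorem}[Theorem \ref{main}]
Every pure symplectic $2$-adic representation of a number field satisfies $W(V)=(-1)^{s(V)}$.
\end{theorem}

No finiteness of Tate--Shafarevich groups is assumed. We do use Arthur's classification \cite{Ar,Ta}, whose last missing ingredients are supplied by the preprints \cite{AG,HD}. We prove nothing here for odd $p$ or for symplectic $\sigma$.

The article is organized around the defect $\fd(V)=(-1)^{s(V)}W(V)$, which is multiplicative in direct sums and invariant under induction. In \S\ref{s1} we define a local sign $\fr$ at $2$, extending the rank one $\varepsilon$-isomorphism of Kato and Nakamura \cite{Na}. The use of such isomorphisms for parity follows \cite{BKNO}. In \S\ref{s2} we show that $\fd\,\fr$ depends only on the mod $2$ trace of $V$. In \S\ref{s3} we prove $\fd=1$ for suitable automorphic representations. Here the root number enters through Arthur's multiplicity formula, an idea of Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU}. Section \ref{s4} lifts monomial mod $2$ representations, by methods of Skinner--Wiles \cite{SW}, Thorne \cite{Th1} and Khare--Wintenberger \cite{KW}. In \S\ref{s5} we reach all mod $2$ traces by tensor induction and by Smith theory as in Treumann--Venkatesh \cite{TV}, and we conclude.

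\medskip\noindent{\bf Notation:} The coefficient field $L/\Q_2$, with integers $\cO$ and residue field $\F$, is enlarged when needed. We fix $\overline\Q_2\cong\mathbb C$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$, $Y^*=Y^\vee(1)$, and $\overline V$ is the semisimplified reduction of $V$. Let $\WW$ be the Witt ring of $\overline\F_2$. Since $\sqrt5\in\WW$, we can write $\chi=\omega\nu^2$ with $\omega=\chi \bmod 4$ and $\nu$ valued in $1+2\WW$. An element of a profinite group is \emph{real} if it is conjugate to its inverse, and \emph{odd} if its order is odd.

\section{The local set up at $2$}\label{s1}
In this section $\pm$ denotes a sign depending only on the ranks of the modules involved. We use two facts from \cite[Ch.~6--8]{Ol}, obtained by passing to the limit over unramified coefficient rings. For a finite group $G$, an element of $K_1(\WW[G])$ is determined by its determinants in the representations of characteristic $0$. For a finite $2$-group $P$, the integral logarithm
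\[\Log=(1-\tfrac12\Psi)\log:K_1(\WW[P])\longrightarrow\WW[\mathrm{Conj}\,P],\qquad \Psi(a[g])=\varphi(a)[g^2],\]
is onto, and its kernel is generated by $P$ and the roots of unity.

Let $D$ be a $(\varphi,\Gamma)$-module for $\Q_2$ over the Robba ring $\mathcal R$ in the variable $X$. Write $\det D=\mathcal R(\delta)=\mathcal Re_\delta$ and put $\Delta(D)=\det R\Gamma(D)\otimes Le_\delta$. If $D$ comes from a Galois representation $Y$, then $Le_\delta=\det Y$ after extending scalars to $\WW$, which we do tacitly.

\begin{prop}\label{eps}
There are bases $\epsilon(D)$ of $\Delta(D)$ with the following properties.
\begin{enumerate}
\item[(a)] They are multiplicative in exact sequences, up to $\pm$.
\item[(b)] For each finite quotient $G$ of $G_{\Q_2}$ there is a trivialization of $\Delta(\WW[G]\otimes\nu)$ over $\WW[G]$ as follows. If $T$ is a lattice with $T/2^N=\rho\otimes\nu$, for a representation $\rho$ of $G$ over $\cO/2^N$, then $\epsilon(T)$ is an integral basis and reduces to the specialization at $\rho$.
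\item[(c)] If $D$ is a successive extension of unramified twists of \'etale modules, local duality pairs $\epsilon(D)$ and $\epsilon(D^*)$ to $\pm\delta(-1)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\gamma\in\Gamma$ with $\chi(\gamma)=\exp 4$, and put $Z=\gamma-1$ and $Z_m=\gamma^{2^{m-2}}-1$. By \cite[\S\S3.1, 4.3, 4.4]{KPX}, the Iwasawa cohomology of $D$ over the cyclotomic $\Z_2$-extension is a perfect complex on the disc $|Z|<1$, with fibre $R\Gamma(D)$ at $0$. Near the boundary, $1-\varphi$ identifies it with the $\{\pm1\}$-coinvariants of $D^{\psi=0}$, placed in degree $1$. Let $b$ be a basis of the inverse of its determinant.

The module $D^{\psi=0}$ is induced from $(1+X)\varphi^m(D)\cong D$. On the latter, $Z_m$ acts as $(1+X)^{a_m}\gamma^{2^{m-2}}-1$ with $a_m\to1$. On any fixed closed annulus this operator tends in norm to multiplication by $X$. So if $e$ is a basis of $D$ and $m$ is large, the vectors $(1+X)\varphi^m(e_i)$ form a basis over the same annulus in the variable $Z_m$. Write their exterior product as $f_m(e)b$. For a matrix $M$ invertible on the annulus we get
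\begin{equation}\label{change}
f_m(eM)/f_m(e)=(\det M)(Z_m)+o(1).
\end{equation}
A unit $f$ on a circle factors uniquely as $cZ^k(1+f_+)(1+f_-)$, where $f_\pm$ have norm $<1$ and involve only positive, respectively negative, powers of $Z$. Put $\langle f\rangle=c$. This symbol is multiplicative and continuous, and constant across an annulus where $f$ is a unit. It equals $f(0)$ for units of the disc, and $\langle f(Z_m)\rangle=\langle f\rangle$. Choose $e$ with $\wedge e=e_\delta$ and define
\[\epsilon(D)=\lim_m\ \delta(2)^m\langle f_m(e)\rangle^{-1}\,b(0)^{-1}\otimes e_\delta .\]
Since $f_{m+1}(e)=f_m(\varphi e)$, successive ratios tend to $1$ by \eqref{change}. So the limit exists and is nonzero. It does not depend on $e$, on $b$, or on the circle. An adapted basis gives (a).

(b) Take an overconvergent integral basis for $T$. By the maximum principle, our vectors form a basis up to the boundary, so $f_m(e)$ is a unit of $\cO_{\mathcal E}=\varprojlim(\cO/2^N)((Z))$. Over this ring the construction still applies \cite[\S VI.1]{Co}, with \eqref{change} holding in the weak topology. Hence $\epsilon(T)\bmod 2^N$ can be computed from any basis of the \'etale module of $T/2^N$.

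The \'etale module of $\WW[G]\otimes\nu$ is free of rank one. It is generated by a unit $R\in\cO'[G]$, where $\cO'$ is a finite unramified Galois extension of $\cO_{\mathcal E}$ (now with coefficients $\WW$). We obtain $f_m\in K_1(\cO_{\mathcal E}[G])$, and $\epsilon(T)$ differs from a fixed trivialization by the limit of
\[\delta(2)^m\,\langle\det\rho(f_m)\rangle^{-1}\,\langle\det\rho(R)\rangle .\]
It suffices to write each factor as $\det\rho$ of an element of $K_1(\WW[G])$ independent of $\rho$. Indeed the first two are defined over a fixed finite extension of $\Z_2$, so a subsequence converges.

The first factor is the determinant of a group element. For the second, diagonalize modulo the radical $J$ of $\WW[G]$ and then factor by successive approximation. This writes a class in $K_1(\cO_{\mathcal E}[G])$ as a product of terms $Z^k\iota+1-\iota$ with $\iota$ idempotent, of an element of $1+Z^{-1}J\langle Z^{-1}\rangle$, and of a unit $f^+$ of $\WW[G][[Z]]$. The symbol is then $\det\rho(f^+(0))$.

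For the third, $\Gal(\cO'/\cO_{\mathcal E})$ multiplies $R$ by elements of $[G,G]$, by the local Kronecker--Weber theorem. The fixed point theorem \cite{CPT} says that $\mathrm{Det}(\cO'[G]^\times)^{\Gal}=\mathrm{Det}(\cO_{\mathcal E}[G]^\times)$. So $R$ is the product of a unit of $\cO_{\mathcal E}[G]$ and an element whose determinants in characteristic $0$ are trivial. Such an element has $\det\rho=1$. This is true over $\WW$, and follows over the Witt ring of any larger algebraically closed field by specializing Witt coordinates.

(c) In rank one, $(1+X)e_\delta$ extends to a basis $b$, and $\epsilon$ is, up to $\pm$, the $\varepsilon$-isomorphism of \cite{Na} for a suitable basis of $\Z_2(1)$. Its duality property is (c). By (a), (c) holds for crystalline representations, which are trianguline. By (b), both sides are analytic on each framed deformation space, and there the crystalline points are Zariski dense \cite{BIP}. This proves (c) for \'etale $D$. An unramified twist does not change the action of $\Gamma$, and $b$ can be chosen analytic in the twist. So (c) extends from unitary twists to all unramified twists.
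\end{proof}

Now let $D$ be symplectic and de Rham, with pure Weil--Deligne representation. Then $H^0(D)=H^2(D)=0$, and $H^1_f(D)$ is Lagrangian for the symmetric Tate pairing. This Lagrangian and the Pfaffian define a basis $o(D)$ of $\Delta(D)$. Define $\fr(D)$ by
\[\epsilon(D)=\pm\,\fr(D)\,W_2(D)W_\infty(D)\,o(D).\]
Suppose $D=D_1\oplus D_1^*$, where $D_1$ is as in (c) and has positive weights. Then $H^1_f(D)=H^1(D_1)$ and $W_2W_\infty=\delta_1(-1)$. By (a) and (c) we can fix the sign in each rank so that $\fr=1$ on all such $D$. Then $\fr$ is multiplicative in orthogonal sums.

\begin{prop}\label{witt}
The number $\fr(D)$ depends only on the class of $D$ in the Witt group of pure symplectic Weil--Deligne representations over $\overline\Q_2$. In particular it is a sign.
\end{prop}
\begin{proof}
By \cite{Be}, $D$ is determined by its Weil--Deligne representation and an arbitrary self-dual Hodge filtration. With fixed weights, these filtrations form a connected projective variety $\mathcal F$. The modules $D_x$, $x\in\mathcal F$, have the same determinant, and contain a fixed $D_0$ with quotient killed by a power of $\log(1+X)$. So the Iwasawa determinants of $D_0$ and $D_x$ agree off $\mathcal F\times$(a discrete set). A basis for $D_0$, multiplied by a meromorphic function of $Z$ alone, therefore gives an analytic family of bases $b_x$. Apply \eqref{change} on a circle without zeros of $\log(1+X)$. It shows that the limit defining $\epsilon(D_x)$ in terms of $b_x(0)$ is independent of $x$. The spaces $H^1_f(D_x)$ are the images of the exponential, so they form a subbundle. Thus $\fr(D_x)$ is analytic on $\mathcal F$, hence constant.

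Let $D,D'$ have the same Weil--Deligne representation and weights $h,h'$. Take sums $P_h,P_{h'}$ of rank two hyperbolic modules as above, with these weights and a common Weil--Deligne representation. Comparing $D\oplus P_{h'}$ with $D'\oplus P_h$ gives $\fr(D)=\fr(D')$.

Finally, given a pure isotropic subobject, choose a filtration with all weights $1$ on it. The resulting $D_1\subset D$ is as in (c), and $H^1_f(D)$ is the preimage in $H^1(D_1^\perp)$ of $H^1_f(D_1^\perp/D_1)$. By (a) and (c), $\fr(D)=\fr(D_1^\perp/D_1)$.
\end{proof}

For a pure symplectic representation $V$ of $G_F$, let $\fr(V)$ be the sign attached to $\Ind_F^\Q V$ at $2$, and put $\fe(V)=\fd(V)\fr(V)$.

\section{Comparison of the parity for congruent representations}\label{s2}
\subsection{A lemma on $2$-groups}
Let $P$ be a finite $2$-group with a character $\omega:P\to\{\pm1\}$. Let $g\mapsto\bar g$ be an anti-automorphism which preserves $\omega$ and has inner square. Put $g^*=\omega(g)\bar g$. This defines an involution of $K_1(\WW[P])$ and a duality on representations.

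\begin{lemma}\label{unit}
Let $u\in K_1(\WW[P])$ satisfy $uu^*=a\in\WW^\times$. There is $\gamma\in P^{\rm ab}$ with $\gamma\bar\gamma=1$ such that, for every $\rho\cong\rho^*$ of even rank $2k$ over $\cO/2^N$,
\[\det\rho(u)\equiv a^k\omega(\gamma)^k\det\rho(\gamma)\pmod{2^{N-2}}.\]
\end{lemma}
\begin{proof}
We may multiply $u$ by any $z/z^*$. Write $x_-$ for the part of $x$ supported where $\omega=-1$. The element $(\log u)_-=(\Log u)_-$ is integral and fixed by the bar. If $\Log z=y=y_-$, then $(\log z/z^*)_-=y+\bar y$. So we may assume $(\log u)_-=\sum a_g[g]$, summed over classes with $g\sim\bar g$, and we may change each $a_g$ by an element of $2\WW$.

For a cyclic $2$-group $\langle t\rangle$ of large order, choose units $E_b(t)$ with $\Log E_b=b[t]$. Then $\log(E_b(t)E_b(-t))=\Psi\log E_b$. Hence for $g$ as above, $E_b(g)E_b(g)^*=E_b(g)E_b(-g)$ is a function of $g^2$, with $\Log$ equal to $\varphi(b)[g^2]$. On elements whose logarithm is supported on $\ker\omega$, $\Log$ commutes with $*$. Apply this to $u/\prod E_{a_g}(g)$. It shows that the sum of the $a_g$, over all $g$ with $g^2$ in a given nontrivial class, lies in $2\WW$. We may assume these sums vanish.

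Thus $(\log u)_-=(\log u_0)_-$, where $u_0$ is a product of elements $E_b(g)/E_b(g')$ with $g^2\sim g'^2$ and of elements $E_b(g)$ with $g^2=1$. For these the lemma holds with $\gamma=1$. Indeed $\rho(g)$ and $-\rho(g)$ have the same characteristic polynomial, which is therefore of the form $f(X^2)$ modulo $2^{N-1}$. That of $\rho(g^2)$ is $f^2$, and by Gauss's lemma it determines the monic polynomial $f$ modulo $2^{N-2}$.

After dividing by $u_0$ we have $(\log u)_-=0$. Then $\Log u=y-\bar y+b[1]$ with $y$ supported on $\ker\omega$. So $u=\zeta\gamma z/z^*$ with $\zeta\in\WW^\times$ and $\gamma\in P^{\rm ab}$. The relation $uu^*=a$ gives $\gamma\bar\gamma=1$ and $\zeta^2=a\,\omega(\gamma)$.
\end{proof}

\subsection{The comparison theorem}
\begin{theorem}\label{residual}
Let $V$ be a pure symplectic representation of $G_\Q$. If $\tr\overline V$ vanishes on all real odd elements, then $\fe(V)=1$. In particular, over any number field, $\fe(V)$ depends only on the function $\tr\overline V$.
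\end{theorem}
\begin{proof}
Let $\dim V=2n$ and $N\ge4$. After enlarging $L$, choose a self-dual lattice $T$ and write $T/2^N=\rho\otimes\nu$. Let $G$ be a finite quotient of $G_\Q$ through which $\rho$ and $\omega$ factor. By compactness we may assume that $\tr\overline V$ vanishes on its real odd elements. Put $g^*=\omega(g)g^{-1}$.

\emph{Step 1: a unit.} Let $S$ contain $2$ and all ramified primes, and let $R\Gamma_c$ denote compactly supported cohomology of $\Z[1/S]$. Artin--Verdier duality \cite[\S5.2]{BF} gives an isomorphism, functorial in the coefficient ring,
\[\det R\Gamma_c(Y^*)\cong\det R\Gamma_c(Y)\otimes\bigotimes_{\ell\in S}\det R\Gamma(\Q_\ell,Y)\otimes\det Y.\]
The last factor comes from the real place. For odd $\ell$, Deligne's constants give a trivialization of $\det R\Gamma(\Q_\ell,Y)$, functorial also for noncommutative coefficients (Yasuda; see \cite{Kak}). Those for $Y$ and $Y^*$ pair to $\det Y(-1)$, and for $Y=V$ it is $W_\ell(V)$ times the acyclic trivialization. Together with Proposition \ref{eps}(b), we get
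\begin{equation}\label{fe}
\det R\Gamma_c(Y^*)\cong\det R\Gamma_c(Y).
\end{equation}
The module $Y=\WW[G]\otimes\nu$ is self-dual with respect to $*$, and $R\Gamma_c(Y)$ has class $0$ in $K_0$. A trivialization of its determinant turns \eqref{fe} into an element $u\in K_1(\WW[G])$. By Proposition \ref{eps}(c) and the product formula for $\det Y(-1)$, the determinant of $uu^*$ in an Artin representation is $a^{d_+}a'^{\,d_-}$, where $d_\pm$ are the multiplicities of the eigenvalues of complex conjugation. It takes the same value at $1$ and at $1^*=\omega$. So $a=a'$, and $uu^*=a$ is a scalar.

For $Y=V$, \eqref{fe} is multiplication by a number congruent to $\det\rho(u)$ modulo $2^N$. Compute it with the Selmer complex of $V$. Its cohomology is $H^1_f(\Q,V)$ in degree $1$ and the dual space in degree $2$, and the two duality pairings are transposes of each other up to a universal sign. The local terms are the $W_\ell$ and $\epsilon/o$. Hence
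\begin{equation}\label{val}
\det\rho(u)\equiv c_n\,\vartheta^{s(V)}\,W(V)\,\fr(V)\pmod{2^N},
\end{equation}
with $c_n$ depending only on $n$, and a universal sign $\vartheta$ which we determine in Step 3.

\emph{Step 2: $\det\rho(u)\equiv a^n \bmod 2^{N-2}$.} The two sides have the same square. By Solomon's theorem, an odd multiple of the trivial character of $G$ is an integral combination of characters $\Ind_H^G1$, with $H=C\rtimes P$, $C$ cyclic of odd order and $P$ a $2$-group. So it suffices to prove the congruence for the restriction of $u$ to such an $H$.

The ring $\WW[H]$ is a product of matrix rings over the $\WW[P_\xi]$, where $\xi$ runs over the $P$-orbits of characters of $C$ and $P_\xi$ is the stabilizer. Accordingly $\det\rho(u)=\prod\det\rho_\xi(u_\xi)$. Two distinct dual orbits together contribute the expected power of $a$. So does $\xi=1$, by Lemma \ref{unit}, because $\det\rho_1=\omega^k$ if $\rho_1$ has rank $2k$.

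There remain the $\xi\ne1$ inverted by some $h\in P$. Here $\bar g=hg^{-1}h^{-1}$. Write $C=C^-\times C'$, where $C^-$ is the product of the Sylow subgroups inverted by $h$. Then $\xi$ is trivial on $C'$. Since $\tr\overline V$ vanishes on $C^-$, the sum $\sum_{\xi'}\mathrm{rk}\,\rho_{\xi\xi'}$ over the characters of $C'$ is even. The permutation $\xi'\mapsto(\xi'^h)^{-1}$ has $2$-power order, preserves these ranks, and fixes only $\xi'=1$. So $\mathrm{rk}\,\rho_\xi=2k$ is even, and Lemma \ref{unit} applies.

Suppose that the resulting $\gamma$ is the transfer of some $y\in\langle P_\xi,h\rangle$. Then $\omega(\gamma)=1$, and $\det\rho_\xi(\gamma)=\det(\Ind\rho_\xi)(y)=\omega(y)^{2k}=1$, as required. We can arrange this. For a quadratic extension $k'/k_0$ of number fields, each invariant element of $G_{k'}^{\rm ab}$ is a transfer, because $H^2(k_0,\Q/\Z)=0$. So we take $u$ to come from a sufficiently large quotient of $G_\Q$, and apply the lemma in $C\rtimes\widetilde P$, for a large $2$-group quotient $\widetilde P$ of the preimage of $H$.

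\emph{Step 3: the constants.} Take two elliptic curves over $\Q$, good ordinary at $2$, with rational points of order $2$ and opposite root numbers. Their Tate modules $V_0,V_1$ have $\fr=1$, and $\fd=1$ by \cite{Mon}. We may choose $G$ so that Steps 1 and 2 apply also to $V_0^n$ and $V_0^{n-1}\oplus V_1$. Then \eqref{val} gives $\vartheta=-1$ and $c_n\equiv a^n \bmod 4$. Hence $\fe(V)=1$.
\end{proof}

\section{Relation with the root numbers in the automorphic case}\label{s3}
\subsection{Automorphic input}
Let $F$ be totally real and $n\equiv3\pmod4$. Let $G=\SO_{2n+1}$ and $G'=\SO_{2n+3}$ be the groups of the sums of squares. They are compact at infinity and split at all finite places. We use the following results of \cite{Ar,Ta,Moe}.

An automorphic representation of either group has a parameter $\boxplus\,\pi_i[d_i]$, and hence a Galois representation. The cuspidal $\pi_i$ give strictly pure compatible systems (see \cite[\S1]{PT}). Local packets are multiplicity free, and semisimplified local parameters are compatible with cuspidal support. For a cuspidal symplectic parameter, every member of the packet occurs. Now let $\psi=\pi\boxplus\psi_2$ be a parameter for $G'$, with $\pi$ cuspidal on $\GL_{2n}$, and with $\psi_2$ either $[2]$ or cuspidal of parallel weight $2$. Let $s$ act by $-1$ on $\psi_2$. A member $\Pi$ of the packet occurs, and then exactly once, if and only if
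\begin{equation}\label{amf}
\prod_{v\nmid\infty}\langle s,\Pi_v\rangle=(-1)^{[F:\Q]}\times\begin{cases}W(\pi)&\text{if }\psi_2=[2],\\ 1&\text{otherwise.}\end{cases}
\end{equation}

\begin{definition}
A representation $V$ of $G_F$ is \emph{good} if it is attached to a regular algebraic cuspidal $\pi$ of symplectic type on $\GL_{2n}$, it is absolutely irreducible on $G_{F(\mu_{2^\infty})}$, and at each embedding its positive weights are at least $3$ and differ by at least $2$.
\end{definition}

\begin{theorem}\label{aut}
If $V$ is good, then $\fd(V)=1$.
\end{theorem}

Let $V$ be good and put $\fg=\mathfrak{sp}(V)$. Thorne's theorem \cite{Th2}, which needs only the irreducibility above, gives $H^1_f(F,\fg)=0$. By purity, the condition $H^1_f$ for $V$, $V(-1)$ and $\fg$ is empty at odd places, and equals $H^1_g$ above $2$.

\subsection{Families with an auxiliary prime}\label{fam}
Some $\gamma\in G_{F(\mu_{2^\infty})}$ has distinct eigenvalues on $V$. Indeed the Lie algebra of the image contains the scalars, by purity and Bogomolov's theorem, and its span contains the Sen operator. No eigenvalue of such a $\gamma$ is $\pm1$.

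Fix $\gamma$, and a finite set $S$ of finite places containing the ramified ones and those above $2$. Choose primes $q_N$ of norm $\equiv1\bmod2^{N+1}$ with $\Frob_{q_N}\to\gamma$ in $G_{F,S}$. Let $\Delta_N$ be the quotient of order $2^N$ of the multiplicative group of the residue field. Fix a sufficiently small level at $S$. At $q_N$, take the parahoric subgroup with Levi factor $\GL_1\times\SO$, and in it the kernel of the map to $\Delta_N$. The integral forms of this level and of fixed weight, localized at a maximal ideal, are free over $\cO[\Delta_N]$. Through the Jacquet module they carry an action of $\GL_1(F_{q_N})$. Each eigenvector gives a pair $(r,\mu)$ such that the semisimplification of $r$ at $q_N$ is $\mu\oplus\chi\mu^{-1}\oplus(\text{unramified})$. Thus for $\tau$ in inertia,
\begin{equation}\label{atq}
\tr r(\Frob^j(\tau-1))=(\mu+\chi\mu^{-1})(\Frob^j(\tau-1)).
\end{equation}

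Let $G_N$ be the Galois group over $F$ of the maximal pro-$2$ extension of $F(\overline V)$ unramified outside $S\cup\{q_N\}\cup\infty$. These groups are quotients of one finitely generated free profinite group $\Phi$, compatibly with their common quotient unramified at $q_N$. For $v\mid2$, consider the annihilator in $\cO[[G_{F_v}]]$ of all representations which become semistable over a fixed large extension and have weights in a fixed large interval. By \cite{Li}, a representation killed by this ideal is again of this kind. Let $\cD_N$ be the quotient of $\cO[[G_N]]$ by these ideals.

Suppose given finite sets $\cZ_N$ of pairs $(r,\mu)$, with $r$ a $\cD_N$-module, and base points $x_N\in\cZ_N$ defined over $\cO$. Let $\T_N$ be the ring of functions on $\cZ_N$ generated by the characteristic polynomials of $r$ and the values of $\mu$. Form the ultraproducts $\T$ and $\cD$ of the $\T_N$ and $\cD_N$. Let $\cA$ be the henselization of $\T$ at the kernel of $\lim x_N:\T\to\cO$. It is reduced, with residue field $L$. In each \'etale neighbourhood, the points coming from sequences $z_N\in\cZ_N$ are dense. We call them \emph{classical}.

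The annihilators in $\cO[[\Phi]]$ of $V$, $1$ and $\chi$ are finitely generated left ideals. Hence an iterated extension of these as $\cD\otimes L$-modules is a continuous representation of $\Phi$, and modulo $2^k$ it is a $\cD_N$-module for almost all $N$. An extension between $V$ and $1$ or $\chi$ is unramified at $q_N$ in the limit, because $\gamma$ has no eigenvalue $1$. So these extension groups are $H^1_f(F,V)$ and $H^1_f(F,V(-1))$.

\subsection{Lowering the Selmer ranks}
\begin{lemma}\label{lower}
Let $V$ be good and put $h_j(V)=\dim H^1_f(F,V(-j))$. Suppose $j=0$ and $h_0\ge2$, or $j=1$ and $h_1\ge1$. Then there is a good $V'$ with the same $W$ and $\fd$, with $h_j(V')<h_j(V)$ and $h_{1-j}(V')\le h_{1-j}(V)$.
\end{lemma}
\begin{proof}
\emph{Choice of $\gamma$.} Take $x\ne0$ in $H^1_f(F,V(-j))$, and let $E$ be the corresponding extension of $\chi^j$ by $V$. First order deformations of the pair $(V,x)$ are governed by a submodule $\fp\subset\mathrm{End}(E)$, with exact sequences
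\[0\to V(-j)\to\fp\to\fg\to0,\qquad0\to\fg(1)\to\fp^*\to V(j)\to0.\]
The Greenberg--Wiles formula gives $H^1_f(F,\fg(1))=0$ and $\dim H^1_f(F,\fp^*)=\dim H^1_f(F,\fp)\ge h_j$. All weights in the second sequence are negative, so its local conditions form exact sequences. Hence $H^1_f(F,\fp^*)$ injects into $H^1_f(F,V(j))$. Choose $b\in H^1_f(F,\fp^*)$ whose image $y$ is nonzero, and not a multiple of $x$ if $j=0$.

Consider the Zariski closure over $L$ of the image of $G_{F(\mu_{2^\infty})}$ in $\fp^*\rtimes\GL(E)$. Because of the scalars, $x$ and $y$ stay independent on the kernel of $V$. So the closure of this kernel maps onto $V(-j)\oplus V(j)$, and its commutators fill $\fg(1)$. Given $\gamma$ with distinct eigenvalues, let $H\in\fg$ be the difference of the projectors onto two dual eigenlines. Let $\widetilde H\in\fp$ be its unique $\gamma$-invariant lift. Translating by $\fg(1)$, we see that we can choose $\gamma$ and $H$ with
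\begin{equation}\label{nonzero}
\langle\widetilde H,b(\gamma)\rangle\ne0 .
\end{equation}

\emph{A tangent vector.} Let $\cZ_N$ come from the forms on $G$ congruent to $V$ and of the same weight. Let $x_N=(V,\mu)$, with $\mu$ given by the first eigenline. Projecting a spherical vector gives an integral eigenvector $\phi$ and an integral eigenfunctional $\phi^*$ for $x_N$, at parahoric level. By Macdonald's formula, $\phi^*(\phi)$ has bounded valuation, since the eigenvalues of $\gamma$ are distinct.

Extend scalars on the free module of forms along $\cO[\Delta_N]\to(\cO/2^N)[\varepsilon]/(\varepsilon^2)$, sending a generator to $1+\varepsilon$, and lift $\phi$ to $\tilde\phi$. Write $(t-t(x_N))\tilde\phi=\varepsilon m_t$. Then $t\mapsto\phi^*(m_t)$ is a derivation of $\T_N$, with value $\phi^*(\phi)$ on the generator. In the limit we get a homomorphism $\cA\to L[\varepsilon]$. Since $V$ is absolutely irreducible, the trace on $\cD$ comes from a representation $V_\cA$ over $\cA$ \cite[Theorem 1.4.4]{BC}. By \eqref{atq}, a generator of inertia at $q_N$ acts on $V_\cA\otimes L[\varepsilon]$, in the limit, as $1+c\varepsilon H$ with $c\neq0$.

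\emph{The rank drops.} Cocycles describing an extension of $\chi^j$ by $V_\cA$ are the solutions of a linear system over $\cA$, whose unknowns are their values on the generators of $\Phi$. Suppose that $h_j\ge h_j(V)$ at all classical points of some neighbourhood. As $\cA$ is reduced, the system then has constant rank, so $x$ lifts to $\cA$ and thus to $L[\varepsilon]$. This gives a $\fp$-valued cocycle $z$. It satisfies the conditions $H^1_f$ at $S$, and it takes the value $c\widetilde H$ on inertia at $q_N$. Apply global reciprocity to $z\cup b$ modulo $2^k$, and let $N$ and then $k$ tend to infinity. Only the term at $q_N$ survives, so $\langle\widetilde H,b(\gamma)\rangle=0$. This contradicts \eqref{nonzero}.

So every neighbourhood contains a classical point $V'$ with smaller $h_j$. It remains to see that the other requirements are open. This is clear for irreducibility on $G_{F(\mu_{2^\infty})}$ and for the bound on $h_{1-j}$. If Frobenius at $q_N$ has no eigenvalue $\pm1$, then $W_{q_N}(V')=\mu(-1)=1$. At $v\in S$ the Weil--Deligne representation varies algebraically (see \cite{WE} for $v\mid2$). Near a pure point, inertia is rigid, and the powers of the monodromy operator remain isomorphisms between the parts of opposite weight. So the monodromy has constant type. The root number is then a regular function with values $\pm1$, hence locally constant. So is the Witt class, because self-dual constituents deform to non-self-dual ones only in pairs. Thus $W$ and $\fr$ are unchanged, and $\fd(V')=\fd(V)$ by Theorem \ref{residual}.
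\end{proof}

\subsection{Vanishing of the Selmer groups determines the sign}
\begin{prop}\label{eis}
If $V$ is good and $h_0(V)=h_1(V)=0$, then $W(V)=1$.
\end{prop}
\begin{proof}
Consider the forms on $G'$ of the level of \S\ref{fam}, with the weight of $\pi\boxplus[2]$ and congruent to it. If $[F:\Q]$ is even, consider also the weight $2$, residually trivial forms on $B^\times/F^\times$, where $B$ is the definite quaternion algebra split at all finite places. To such a form, with Galois representation $U$, we attach $V\oplus U$. Let $\cZ_N$ consist of all the resulting pairs and of $x_N=(V\oplus1\oplus\chi,\mu)$, where $\mu$ is the exponent of the trivial representation of $\mathrm{PGL}_2$.

\emph{Step 1: near $x_N$, every point contains $V$.} The image of $\T_N\otimes\cD_N$ in $\prod_{\cZ_N}\mathrm{End}(r)$ is a Cayley--Hamilton algebra with boundedly many generators. By Shirshov's theorem it has boundedly many generators as a module. Over $\cA$ we thus get a finite generalized matrix algebra, with blocks indexed by $V,1,\chi$ \cite[Theorem 1.4.4]{BC}. There are no nontrivial extensions between $V$ and the two characters. By \cite[Theorem 1.5.5]{BC}, the off-diagonal modules satisfy $\cA_{V,1}=\cA_{V,\chi}\cA_{\chi,1}$ and $\cA_{V,\chi}=\cA_{V,1}\cA_{1,\chi}$. By Nakayama's lemma they vanish, and likewise with the indices reversed. So a deformation $V_\cA$ of $V$ splits off. It is self-dual, by uniqueness of this splitting.

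Let $J\subset\cA$ be generated by the matrix entries, in $V_\cA$, of the finitely many generators of the annihilator of $V$. Modulo $J$, the representation $V_\cA$ is constant. If $J\ne0$, a linear form on $J/\mathfrak m_\cA J$ gives a nonzero class with values in $\fg$. It is unramified at $q_N$ by \eqref{atq}, because $\lim\mu(\Frob)=1$ is not an eigenvalue of $\gamma$. So it lies in $H^1_f(F,\fg)=0$, a contradiction. Hence $J=0$.

We obtain $t_N\in\T_N$, with $\lim t_N(x_N)\ne0$, such that for almost all $N$ every $r$ with $t_N(r,\mu)\ne0$ contains $V$. Multiplying by further factors, we make $t_N$ vanish when $\mu(\Frob)$ is an eigenvalue on $V$, and at $V\oplus\eta\oplus\eta\chi$ for each of the finitely many quadratic characters $\eta\ne1$ of $\Phi$.

\emph{Step 2: such points are endoscopic.} We claim that a form on $G'$ at which $t_N\ne0$ has parameter $\pi\boxplus[2]$, or $\pi\boxplus f$ with $f$ cuspidal of weight $2$. Since $V$ is irreducible, the only alternative is a cuspidal parameter $\pi'$ on $\GL_{2n+2}$. By \cite[Theorem D]{PT}, $r_\ell(\pi')$ is then irreducible for some $\ell$. On the monodromy group of $r_\ell(\pi')\oplus r_\ell(\pi)$, the second characteristic polynomial divides the first. So the weights of a maximal torus in $r_\ell(\pi')$ are those in $r_\ell(\pi)$ and two more, $u$ and $u'$, which the normalizer permutes.

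Normalize the Hodge--Tate weights to be symmetric about $0$, so that $u,u'$ have weights $\pm\frac12$. By irreducibility, there is a root $\alpha$ such that $u+\alpha$, say, occurs in $r_\ell(\pi)$. The Hodge--Tate weight of $\alpha$ has size at least $2$, so the reflection in $\alpha$ cannot send $u$ to $u'$. It therefore fixes $u$, and $u-\alpha$ also occurs in $r_\ell(\pi)$. Then two weights of $\pi$ have sum $\pm1$, contrary to the gaps between them.

\emph{Step 3: a trace computation.} For $v\in S$, fix $\tau_v$ in the packet of $\pi_v$ on $G$, and let $J_v$ be the Langlands quotient of $|\cdot|^{1/2}\rtimes\tau_v$. It lies in the packet of $\pi_v\boxplus[2]$, with $\langle s,J_v\rangle=1$ \cite[Proposition 7.4.1]{Ar}. Only finitely many irreducible representations have the semisimplified parameter of $\pi_v\boxplus\eta[2]$ with $\eta$ unramified and $\eta^2=1$. Choose a Hecke operator $h_v$ in the Bernstein block of $J_v$, with trace $1$ on $J_v$ and trace $0$ on the others. We take the level at $S$ to fix $h_v$.

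If $h_v$ has nonzero trace on a member of the packet of $\pi_v\boxplus f_v$, then $f_v$ is an unramified principal series, induced from $\mu_v$ say. That packet consists of the $\mu_v\rtimes\tau$, with $\tau$ in the packet of $\pi_v$, and $\langle s,\cdot\rangle=1$ on it. The sum $\sum_\tau\tr(h_v\mid\mu_v\rtimes\tau)$ is a symmetric Laurent polynomial in $\mu_v$, equal to $1$ at $|\cdot|^{1/2}$. Let $h_v'$ be the spherical function on $\mathrm{PGL}_2(F_v)$ with this Satake transform.

At $q_N$, the packet is induced from $n$ unramified characters and a representation of $\mathrm{PGL}_2$. The operator $t_N$ vanishes at the exponents coming from those characters. By the geometric lemma, its trace is the same as its trace on the $\mathrm{PGL}_2$ factor.

Suppose $W(V)=-1$ and apply \eqref{amf}. If $[F:\Q]$ is odd, only $\pi\boxplus[2]$ contributes, and
\[\tr\Big(t_N\prod h_v\Bigm|G'\Big)=t_N(x_N).\]
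If $[F:\Q]$ is even, exactly the $\pi\boxplus f$ contribute, and by Jacquet--Langlands
\[\tr\Big(t_N\prod h'_v\Bigm|B^\times/F^\times\Big)-\tr\Big(t_N\prod h_v\Bigm|G'\Big)=t_N(x_N).\]
Up to a bounded denominator, these are traces of $\cO[\Delta_N]$-linear endomorphisms of free $\cO[\Delta_N]$-modules. Such traces are divisible by $2^N$. So $t_N(x_N)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aut}]
Suppose $\fd(V)=-1$. Twisting by a quadratic character which is trivial at $S$, and nontrivial at exactly one real place, changes $W$ by $(-1)^n=-1$. It preserves $\fd$, by Theorem \ref{residual}. So we may assume $W(V)=-1$, and then $h_0(V)$ is even. Repeated use of Lemma \ref{lower} keeps $h_0$ even and ends with $h_0=h_1=0$ and $W=-1$. This contradicts Proposition \ref{eis}.
\end{proof}

\section{Lifting monomial representations}\label{s4}
Let $K$ be a number field with an automorphism $\iota$ of order $2$. Let $K_0$ be the largest totally real or CM subfield on which $\iota$ induces complex conjugation, and let $F_0=K_0^+$. Assume $d=[K:K_0]>6$. Let $\theta:G_K\to\overline\F_2^\times$ satisfy $\theta^\iota=\theta^{-1}$, and put $\bar r=\Ind_K^{K_0}\theta$. In case (S), where $K_0=F_0$, the representation $\bar r$ is symplectic. In case (U), where $K_0\neq F_0$, it is conjugate self-dual.

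Call $\theta$ \emph{generic} if the image of $\bar r$ contains a diagonal matrix of prime order $>d$ with distinct entries. Then $\bar r$ is absolutely irreducible. All auxiliary fields below are chosen linearly disjoint over $K_0$ from the Galois closure of the field cut out by $\bar r$.

\begin{prop}\label{lift}
Let $g\in G_{F_0}$ be odd, and let finitely many generic $\theta$ be given. There is a totally real $F\supset F_0$, fixed by $g$, such that each $\bar r|_{G_{FK_0}}$ has cuspidal automorphic lifts of all regular weights. In case (S) the lifts are symplectic. In case (U) they are conjugate self-dual, and we require the normalized weights to have sum $0$ at each embedding.
\end{prop}

We treat one $\theta$; every step can be done for finitely many at once. Lifts have multiplier $\chi^{1-d}$, and determinant $\chi^{d(1-d)/2}$ times the Teichm\"uller lift of $\det\bar r$. The obstruction to extracting a conjugate self-dual $d$-th root of $\det\bar r$ is a class of odd order in an $H^2$, and it dies over a solvable totally real extension. Over the CM fields in the next two subsections we may therefore twist, and assume $\det\bar r=1$.

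\subsection{Potential residual automorphy}
\begin{lemma}\label{dwork}
Over some CM field $E_1\supset K_0$, Galois over $F_0$, the representation $\bar r$ comes from an ordinary conjugate self-dual cuspidal representation with trivial central character.
\end{lemma}
\begin{proof}
We follow \cite[\S\S4--6]{BLGHT}. The new point is the choice of parameters, which in characteristic $2$ must allow both types of complex conjugation.

Put $f=(X+1)^d+aX$. This polynomial is separable for $a\ne0$. Call a prime bad if it ramifies in the field to be avoided. Over $\F_2((a))$, the roots of $f$ are principal units of a finite extension. We may take its residue field $\F_{q_1}$ to contain the values of $\theta$, with $q_1\equiv1$ modulo the odd bad primes. Let $k$ be the part of $q_1-1$ made of bad primes. The roots have $k$-th roots in the same local field, and these generate the function field of a geometrically irreducible curve over $\F_{q_1}$. Let $q=q_1^e$ with $e$ a large prime. By Weil's bound there is a generator $a$ of $\F_q/\F_2$ for which all roots of $f$ are $k$-th powers in $\F_q$. They then lie in $\mu_N$, where $N=(q-1)/k$ has no bad prime factor.

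Take the eigenspace in the cohomology of $\sum X_i^N=Nt\prod X_i$ whose label lists $0$ exactly $d+1$ times, omits the $d$ residues given by the roots of $f$, and lists every other residue once. By \cite{Katz} it is the pull-back by $t\mapsto t^N$ of a hypergeometric local system of rank $d$. Modulo a prime above $2$, its monodromy group is generated by a transvection $T$ at $1$ and a unipotent $B$ at $\infty$. The product $TB$ has characteristic polynomial $f$ or its reciprocal.

Since $f(1)\ne0$, this group is irreducible and $B$ is a single Jordan block. Since $TB$ has odd order, the group is generated by conjugates of $T$, so it is also the monodromy group on the $t$-line. By \cite[Theorem II]{Kan}, as $d>6$, such a group is monomial, or preserves a bilinear or hermitian form, or is $\SL_d$ of a subfield. In the monomial case $f$ would be $(X^j+\lambda)(X^{d-j}+\lambda^{-1})$ with $d$ a power of $2$, which is false. The coefficients of $X$ and $X^{d-1}$ exclude forms and proper subfields. So the group is $\SL_d(\F_q)$. We twist by the inverse of the character acting on the invariants at $\infty$. Then the determinant is a power of $\chi$.

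For real $t$, complex conjugation and Poincar\'e duality define a symmetric form $\beta$ on the mod $2$ fibre. Up to $\SL_d(\F_q)$, a form of given determinant is determined by whether it is alternating. If $d$ is odd it never is, so let $d$ be even. For $t>1$, both $T$ and $B$ are self-adjoint, so $Tv=v+\beta(v,w)w$ for some $w$. Then
\[\frac{\det(X-TB)}{\det(X-B)}=1+\sum_{j\ge1}\beta(B^jw,w)X^{-j}.\]
By the choice of $f$, only odd $j$ occur. So $\beta(B^jw,B^jw)=0$ for all $j\geq 1$. These vectors span, so $\beta$ is alternating. For $t<1$ the form becomes $\beta(v,v')+\beta(v,w)\beta(v',w)$, which is not alternating.

Consider the variety of isomorphisms between $\bar r$ and the mod $2$ fibres which respect pairings and volume forms. We have shown that it is geometrically irreducible and has points at all real places. Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT} gives a totally real point with $v(t)<0$ for all $v\mid2$. Its fibre is a pure, regular, totally odd polarized compatible system, so it is potentially automorphic \cite[Theorem 2.1]{PT}. It has consecutive weights and is Steinberg above $2$. Hence it is cuspidal, and ordinary by \cite{Ge}.
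\end{proof}

\subsection{An ordinary lifting theorem}
We recall the standard count (cf.\ \cite[\S4.1]{Ki}). Let $\fg$ be $\mathfrak{sp}_d$ or $\mathfrak{sl}_d$, with Borel subalgebra $\fb$. Consider polarized lifts unramified outside $\Sigma\sqcup Q$, with extra frames at the places of $\Sigma$, where $\Sigma$ contains all places above $2\infty$. Let $h^0=\dim H^0(\fg^*)$. Let $h^1$ be the dimension of the space of classes in $H^1(\fg^*)$ which are unramified outside $\Sigma$ and trivial at $Q$. By Poitou--Tate duality, the global ring is generated over the local lifting rings at $\Sigma$ by
\begin{equation}\label{gens}
\dim\fg+h^1-h^0+\sum_{q\in Q}h^0(q,\fg^*)
\end{equation}
elements. The generators outnumber the relations by at least $\dim\fg-h^0$, and by at least $\dim\fg$ if $Q\ne\emptyset$. The framed ring is finite free over a power series ring in $(|\Sigma|+1)\dim\fg$ variables over the unframed one.

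At a real place, the odd lifts have relative dimension $\dim\fb$. At a place $v\mid2$ of degree $d_v$, lifts with an invariant flag have a presentation of expected relative dimension $\dim\fg+d_v\dim\fb$. Let $\Lambda$ be the Iwasawa algebra of the inertial diagonal characters. Adding up, flagged deformations have expected dimension $\dim\Lambda$.

We now make solvable base changes to a CM field $E$. We arrange that $E/E^+$ is unramified and split above $2$, that $4\mid[E^+:\Q]$, and that $\bar r$ is trivial above $2$ and unramified elsewhere. We use ordinary forms with trivial central character on the definite unitary group \cite[\S2]{Ge}. At one split place $v_a$, where Frobenius has distinct eigenvalues, we take pro-$v_a$ Iwahori level. Then all isotropy groups modulo the centre have odd order.

We may assume that the form of Lemma \ref{dwork} is unramified outside $2$. Indeed, after a solvable base change, Iwahori level at an odd place is congruent to a type made of distinct characters of $2$-power order, and a further base change kills these characters. This is the trick of Skinner and Wiles. Another base change makes the inertial characters trivial on the torsion of the local units. So we take for $\Lambda$ a power series ring in $(d-1)[E^+:\Q]$ variables.

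Let $\mathcal Y$ be the scheme of polarized deformations which are unramified outside $2$, equipped with flags and a point of $\Spec\Lambda$. It is projective over its image $\Spec R$ in the product of the deformation space and $\Spec\Lambda$.

\begin{lemma}\label{RT}
Replace $E$ by a high layer of its cyclotomic $\Z_\ell$-extension, for an auxiliary odd prime $\ell$. Then $\Spec R$ is a union of Hida families. In particular $R$ is finite over $\Lambda$, and its points of regular arithmetic weight are automorphic.
\end{lemma}
\begin{proof}
Let $Z\subset\Spec R$ be the union of the Hida families unramified at $v_a$. It is nonempty and finite over $\Lambda$. Suppose that its complement is nonempty, with closure $Z'$. The closed fibre of $\mathcal Y$ is a connected flag variety, whose dimension is bounded in the tower. Apply Grothendieck's connectedness theorem to the above presentations of the local rings of $\mathcal Y$. It gives $\dim(Z\cap Z')\ge\dim\Lambda-c$, with $c$ independent of the layer.

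\emph{A generic prime.} By \cite[Lemma 1.9]{Th1}, $Z\cap Z'$ contains a prime $\mathfrak q$ of dimension one and characteristic $2$ which avoids any given countable family of closed subsets of $\Spec\Lambda$ of codimension $>c+2$. Let $\rho$ be the corresponding representation over $\kappa=\F((y))$. The local degrees tend to infinity. So we can require that at each $v\mid2$ the diagonal characters satisfy no multiplicative relation, other than having product $1$.

The Zariski closure of $\rho(G_E)$ is then irreducible and contains a maximal torus of $\SL_d$. If it is not $\SL_d$, its identity component is a Levi subgroup. Then $\rho=\Ind_{L'E}^E\rho_1$, where $L'\supsetneq E^+$ and $\rho_1$ is conjugate self-dual for $L'E/L'$. By genericity, the residual blocks are sums of coordinate lines. So we may take $L'$ inside the subfield of $KE$ fixed by the involution which is $\iota$ on $K$ and complex conjugation on $E$. By maximality of $K_0$, the field $L'$ is not totally real.

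The units of norm one in $L'E/L'$ therefore contain, rationally, the regular representation of the Galois group of the layer. By the Baker--Brumer theorem, the rank of their $2$-adic closure is at least the degree of the layer. The character $\det\rho_1$ is unramified outside $2$, so it kills this closure up to finite index. At the places above each $v\mid2$, it is given by the products of the diagonal characters over the parts of a partition. So this case lies over finitely many closed subsets of $\Spec\Lambda$ of unbounded codimension. We avoid them too. Thus $\rho(G_{E(\mu_{2^\infty})})$ is Zariski dense in $\SL_d$.

\emph{Taylor--Wiles primes.} Here $\fg^*=\mathfrak{pgl}_d(\kappa)$, and it has no invariants under $G_{E(\mu_{2^\infty})}$. Suppose that a class $z\in H^1(E^+,\fg^*)$ is trivial on each regular semisimple element of this subgroup. Then the corresponding deformation of the absolutely irreducible module $\mathfrak{sl}_d/\text{centre}$ has constant trace, so it is trivial. Hence the restriction of $z$ comes from an algebraic cocycle of $\SL_d$ in $\mathfrak{pgl}_d$. Since $H^1(\SL_d,\mathfrak{gl}_d)=H^2(\SL_d,\kappa)=0$, we get $z=0$. So for each $N$ there is a set $Q_N$ of split primes of norm $\equiv1\bmod2^N$, of fixed size, with regular semisimple Frobenius elements and with $h^1=0$.

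\emph{Patching at $\mathfrak q$.} Adjoin the variable $y$ to every ring, and complete at the kernel of the map to $\kappa$. All rings then have residue field $\kappa$, and \eqref{gens} applies with coefficients $\kappa$. Take $\Sigma=\{v\mid2\infty\}\cup\{v_a\}$. The rings at $v\mid2$ are formally smooth, because the diagonal characters are distinct. The real rings are completions of the scheme of symmetric matrices with fixed determinant. Its special fibre is a hypersurface which is singular only along the alternating matrices, so it is geometrically normal. The ring at $v_a$ is a power series ring over the group ring of a finite $2$-group.

Let $R_\infty$ be the power series ring, in the number \eqref{gens} of variables, over the completed tensor product of these rings. It has exactly one component unramified at $v_a$, and it is equidimensional of dimension
\[1+(|\Sigma|+1)\dim\fg+(d-1)\big([E^+:\Q]+|Q_N|\big).\]
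Take the dual of the ordinary forms with Taylor--Wiles level at $Q_N$, completed at $\mathfrak q$ and projected to one ordering of the Frobenius eigenvalues. It is free over the completion of $\Lambda[\Delta_{Q_N}]$. Its coinvariants have the same rank and support as the module without $Q_N$, since the eigenvalues are distinct and the norms are $1$ in $\kappa$.

Patch the framed modules by ultraproducts, which only extends the coefficients faithfully flatly. We get an $R_\infty$-module which is finite free over a regular ring of the dimension just displayed. Its support is therefore a union of components. It contains the component unramified at $v_a$, because it contains points of $Z$ of characteristic $0$. The framed completion of $R$ is cut out of that component by $(d-1)|Q_N|$ equations. So every component of $\Spec R$ through $\mathfrak q$ lies in the support of the ordinary forms and has dimension at least $\dim\Lambda$. Hence it lies in $Z$, contradicting $\mathfrak q\in Z'$.
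\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Enlarge $E_1$ by a solvable extension, keeping it Galois over $F_0$. We arrange that, above $2$ and the primes ramified in $\bar r$ or $K_0$, the completions of $E_1^+$ split $K_0$ and $\bar r$. We also arrange that its local degrees above $2$ are divisible by a power of $2$ exceeding $d^2$. Let $F$ be the subfield of $E_1^+$ fixed by $g$. Then $E_1^+/F$ is cyclic of odd degree. So at those places of $F$, the representation $\bar r$ is a sum of characters of odd order.

Consider flagged deformations over $F$, symplectic in case (S) and conjugate self-dual in case (U). At the odd ramified places, let inertia act through its residual image. Teichm\"uller lifts show that these local rings have relative dimension $\dim\fg$. Odd lifts exist at the real places, since $\bar r$ is induced from a character. Take $Q=\{w\}$, where $w$ splits in $FK_0$ and has distinct Frobenius eigenvalues. At $w$, every lift is a sum of tame characters of bounded order on inertia. By the count above, the flagged scheme $\mathcal Y_F$ has dimension at least $\dim\Lambda_F$.

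Choose $E$ as in Lemma \ref{RT}, solvable over $E_1$, so large that all these deformations restrict to points of $\Spec R$. Restriction is a finite map, because a deformation with finite image in characteristic $2$ has constant traces. So the scheme obtained from $\mathcal Y_F$ by forgetting the flags is finite over $\Lambda_F$. A coincidence of two diagonal characters at $v$ lowers the dimension by more than $d^2$, while the flags at $v$ add at most $d^2$. So on a component of dimension at least $\dim\Lambda_F$, the flags are generically unique. That component maps onto a component of $\Spec\Lambda_F$.

The latter contains a finite order twist of every regular weight. The corresponding lifts are automorphic over $E$ by Lemma \ref{RT}, and over $FK_0$ by solvable descent \cite[Lemma 1.4]{BLGHT}.
\end{proof}

\section{Multiplicities and root numbers}\label{s5}
\subsection{Generating all mod $2$ traces}
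\begin{definition}
Let $F$ be totally real. A function $\phi:G_F\to\overline\F_2$ is \emph{flexible} if there are finite sets $A_\tau\subset\Z\setminus\{0\}$, indexed by the embeddings of $F$, with the following property. For all odd positive integers $m_\tau$, there is an orthogonal weakly compatible system, pure of weight $0$, with regular Hodge--Tate weights $m_\tau A_\tau$ and mod $2$ trace $\phi$.
\end{definition}

Flexible functions vanish at $1$. They are closed under sums and products: use the sets $A_\tau\cup MA_\tau'$ and $A_\tau+MA'_\tau$, with $M$ large and odd. In the same way, tensor products of two lifts from Proposition \ref{lift}, induced to $F$ in case (U), show that $(\tr\Ind_K^{F_0}\theta)^2$ is flexible over $F$.

\begin{prop}\label{SWe}
For any self-dual mod $2$ representation of $G_\Q$ of even dimension, the trace agrees on all real odd elements with a flexible function.
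\end{prop}
\begin{proof}
Let $g\ne1$ and $g'$ be real odd elements which are not conjugate. We first separate them by a flexible function. Choose a finite quotient $\Gal(N/\Q)$ in which $g$ is nontrivial and not conjugate to $g'$. We also let $N$ contain an $A_7$-extension which is not totally real.

In this quotient let $C=\langle g\rangle$. Let $P$ be a Sylow $2$-subgroup of $\{y:ygy^{-1}=g^{\pm1}\}$, and let $P_0$ be the centralizer of $g$ in $P$. Let $K$ be the fixed field of $CP_0$, and let $\iota$ generate $P/P_0$. Then $d>6$, because $CP_0$ is solvable and so has index at least $7$ in the $A_7$ quotient. The characters $\xi$ of $C$ satisfy $\xi^\iota=\xi^{-1}$.

Take a large prime $m$, and many characters $\lambda_i$ of $G_K$ of order $m$, each ramified at a single place, above distinct primes which split in $N$. Some nontrivial product $\xi_0$ of powers of the $\lambda_i/\lambda_i^\iota$ is trivial on all conjugates of $g$ and $g'$ lying in $G_K$, since these impose finitely many linear conditions. The inertia groups show that every $\xi\xi_0$ is generic. So the functions $\phi_\xi=(\tr\Ind_K^{F_0}\xi\xi_0)^2$ are flexible over some field $F$ fixed by $g$. The index of $CP_0$ in the centralizer of $g$ is odd. By orthogonality of characters,
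\begin{equation}\label{delta}
\sum_\xi\xi(g)^{-2}\phi_\xi(g)=1,\qquad\sum_\xi\xi(g)^{-2}\phi_\xi(z)=0\ \text{ for all conjugates $z\in G_F$ of $g'$.}
\end{equation}

List each $\phi_\xi$ twice, as $\phi_1,\phi_2,\dots$, with compatible systems $\mathcal R_i$. For $y\in G_\Q$ consider the polynomial
\[\mathcal N(y)=\prod_x\Big(1+\sum_iX_i^{l}\,\phi_i(x^{-1}y^lx)\Big),\]
where $x$ runs over the orbits of $y$ on $G_\Q/G_F$, and $l$ is the length of the orbit. Its nonconstant coefficients are the mod $2$ traces of the multigraded summands of the tensor induction of $1\oplus\bigoplus\mathcal R_i$. These are flexible over $\Q$: give the multipliers for different pairs $(i,\tau)$ very different sizes.

Suppose $\mathcal N(g)=\mathcal N(g')$. Then the linear form $1+\sum X_i\phi_i(g)$, which involves at least two variables, divides a factor $1+\sum X_i^l\phi_i(z)$ of $\mathcal N(g')$. As $l$ is odd, this Fermat polynomial is irreducible. So $l=1$ and $\phi_i(z)=\phi_i(g)$ for all $i$, contradicting \eqref{delta}.

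Thus flexible functions form a ring which separates the points of the profinite set of real odd classes. Their $\overline\F_2$-span therefore contains every locally constant function on that set which vanishes at $1$. In particular it contains the given trace. By compactness, the resulting linear relation holds on the real odd classes of a finite quotient.

On those classes, each function involved is an $\F_2$-combination of the traces of the self-dual simple modules. These traces are linearly independent there. Indeed the Brauer character table is invertible over $\WW$, and we may take Tate cohomology for the duality. So the coefficients of the relation can be taken in $\F_2$.
\end{proof}

\begin{lemma}\label{smith}
Let $F$ be totally real, and let $U$ be attached to a cuspidal representation $\pi$ of orthogonal type whose weights are nonzero and differ by at least $2$. There are good $V,V'$, with the same Weil--Deligne representations above $2$, such that $\tr\overline V=\tr\overline U$ and $\tr\overline V{}'=0$.
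\end{lemma}
\begin{proof}
Let $\tau$ be induced from a residually trivial anticyclotomic Hecke character of a CM quadratic extension, chosen so that $\pi\boxplus\tau$ has nontrivial discriminant. There is then a positive definite quadratic space $Y$ of this dimension and discriminant, with $\SO(Y)$ quasi-split at all finite places. Take the trivial characters at the finite places. The multiplicity formula \cite{Ta} becomes a single condition on archimedean signs. That sign changes when, at one real place, the weight of $\tau$ moves past the largest weight of $\pi$. So $\pi\boxplus\tau$ occurs for a suitable $\tau$. At deep level we get a mod $2$ eigenfunction on $\SO(Y)$, on which the Kneser neighbour operator $T_v$ acts by $\tr\overline U(\Frob_v)$.

For large $n\equiv3\pmod4$, the sum of $2n+1$ squares decomposes as $Y\oplus Y'$. On the constant function of $\SO(Y')$, $T_v$ acts by the number of isotropic lines. This is even, because $\dim Y'$ is odd. Let $H=\SO(Y)\times\SO(Y')$ and $j=(-1,1)\in H(F)$. Choose a small level in $G$ normalized by $j$.

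At a good odd place, the self-dual lattices fixed by $j$ are the split ones. So restriction from $G$ to $H$ is a homomorphism of spherical Hecke algebras modulo $2$, and it sends $T_v$ to $T_v\otimes1+1\otimes T_v$. The matrix entry of a Hecke operator $h$ between $x,y\in H(\mathbb A^\infty)$ is $\sum_{\gamma\in G(F)}h(x^{-1}\gamma y)$. Conjugation by $j$ pairs off the terms with $\gamma\notin H(F)$. So an operator which kills the mod $2$ forms on $G$ also kills those on $H$. Hence the eigenvalues $\tr\overline U(\Frob_v)$ occur on $G$. The constant function on $G$ gives the eigenvalues $0$.

A pro-$2$ group has fixed vectors in every nonzero smooth mod $2$ module. So both systems of eigenvalues lift to forms of any prescribed weight which contain a prescribed simple supercuspidal type at each $v\mid2$. By \cite{AHKO}, the local parameter is irreducible with Swan conductor $1$. It is not induced from a quadratic extension, since its Swan conductor would then be even or at least $n$. So the Galois representations are irreducible over $F_v(\mu_{2^\infty})$, and they are good for suitable weights.
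\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{main}
Every pure symplectic $2$-adic representation $V$ of a number field has $W(V)=(-1)^{s(V)}$.
\end{theorem}
\begin{proof}
By induction of representations we may work over $\Q$. By Proposition \ref{SWe}, $\tr\overline V$ agrees on real odd elements with the mod $2$ trace of a pure regular orthogonal system, whose weights we take divisible by $3$. By \cite[Theorem 2.1]{PT} and its proof, this system is a sum of systems which become cuspidal automorphic over a totally real Galois field $F'$, each with a member which stays irreducible there. They are then automorphic over every subfield $F_i$ with $F'/F_i$ solvable.

By Solomon's theorem, the trivial character of $\Gal(F'/\Q)$ is an integral combination of the $\Ind_{F_i}^\Q1$. So Lemma \ref{smith} gives good $V_k,V_k'$ over such fields, with
\[\tr\overline V=\sum_k\tr\Ind^{\Q}(\overline V_k\oplus\overline V{}'_k)\quad\text{on real odd elements,}\qquad\fr(V_k)=\fr(V_k').\]
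Theorems \ref{residual} and \ref{aut} give $\fe(V)=\prod_k\fd(V_k)\fd(V_k')=1$. Thus $\fd(V)=\fr(V)$ for every $V$.

It remains to show that $\fr=1$. By Proposition \ref{witt}, it suffices to treat a discrete symplectic parameter $\phi$ of $\Q_2$. Take $n\equiv 3\pmod 4$ large. By the Plancherel density theorem \cite{Sh}, there is a form on $G/\Q$ of very regular weight which is Steinberg at $3$, and whose parameter at $2$ is the sum of $\phi$ and of pairs of mutually inverse unitary characters. Its Galois representation $V$ is good, since inertia at $3$ contains a regular unipotent element. Hence $\fr(\phi)=\fr(V)=\fd(V)=1$ by Theorem \ref{aut}.
\end{proof}

\begin{cor}\label{twists}
For every abelian variety $A$ over a number field $F$ and every irreducible orthogonal representation $\sigma$ of $\Gal(K/F)$, we have $W(A/F,\sigma)=(-1)^{s_2(A,\sigma)}$.
\end{cor}
\begin{proof}
A polarization makes $V=V_2A\otimes\sigma$ symplectic, and $V$ is pure. Its root number is $W(A/F,\sigma)$. Moreover $H^1_f(F,V)=(H^1_f(K,V_2A)\otimes\sigma)^{\Gal(K/F)}$ has dimension $s_2(A,\sigma)$. Apply Theorem \ref{main}.
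\end{proof}

\begin{example}
Let $E:y^2+y=x^3-x$. It has conductor $37$, root number $-1$, and no rational point of order $2$. Let $K/\Q$ be any $A_5$-extension unramified at $37$. The irreducible representations of $A_5$ are orthogonal with trivial determinant, so $W(E/\Q,\sigma)=(-1)^{\dim\sigma}$. Hence each of the two irrational representations of dimension $3$ occurs an odd number of times in the dual of $S_2(E/K)$. The corank of $S_2(E/K)$ is at least $1+3+3+5=12$.
\end{example}

\end{document}
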